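# Factor two is the threshold for distributed diameter approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** One breadth-first search 2-approximates the diameter $D$ of an unweighted, undirected network in $O(D)$ rounds of the CONGEST model. We prove that every $(2-\varepsilon)$-approximation needs $n^{\Omega(1/\log(1/\varepsilon))}$ rounds, even on sparse networks of constant diameter. Polynomial lower bounds were previously known only for ratios below $11/6$. The bound is unconditional, and its exponent matches that of the best known algorithm up to an absolute constant factor.

## 1. Introduction

In the CONGEST model, the $n$ nodes of a connected graph communicate in synchronous rounds, sending $O(\log n)$ bits per edge per round. All graphs here are unweighted and undirected, and logarithms are binary. A *$(\rho,A)$-approximation* of the diameter $D$ is a number $\hat D$ with $D/\rho-A\le \hat D\le D$.

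The best previous bounds, allowing a constant additive error $A$, are as follows.

| Ratio | Rounds | Source |
|---|---|---|
| $2$ | $O(D)$ | breadth-first search |
| $3/2$ | $\tilde O(\sqrt n+D)$ | [LP13, HPRW14] |
| $2-2^{-j}$ | $\tilde O(n^{1/(j+1)}+D)$ | [ACDEV20, Thm. 1.9], implementing [CGR16] |
| below $3/2$ | $\tilde\Omega(n)$ | [FHW12, HW12, ACK16] |
| below $5/3$, $7/4$, $11/6$ | $\tilde\Omega(n^{1/3})$, $\tilde\Omega(n^{1/4})$, $\tilde\Omega(n^{1/6})$ | [GKP20] |

Ancona et al. [ACDEV20] left the trade-off for ratios in $[3/2,2)$ as an open problem. To my knowledge, even a $1.9$-approximation in $\tilde O(D)$ rounds had not been ruled out. The scheme of [CGR16] also remains the best sequential one as the ratio approaches 2 [KRQV26].

**Theorem 1.** There is an absolute constant $c>0$ with the following property. Fix $\varepsilon\in(0,1/2]$ and $A\ge0$. For all sufficiently large $n$, any CONGEST algorithm that computes a $(2-\varepsilon,A)$-approximation of the diameter with probability at least $2/3$ needs at least
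$$n^{c/\log(1/\varepsilon)}$$
rounds. This holds on graphs with at most $2n$ edges and diameter bounded in terms of $\varepsilon$ and $A$. It also holds in the quantum CONGEST model.

Let $\alpha(\varepsilon)$ be the infimum of the exponents $\alpha$ for which ratio $2-\varepsilon$, with some constant additive error, is achievable in $\tilde O(n^\alpha+D)$ rounds. Theorem 1 and the third row of the table give
$$\frac{c}{\log(1/\varepsilon)}\le\alpha(\varepsilon)\le\frac1{\log(1/\varepsilon)}.$$
In particular, the pattern $\alpha(\varepsilon)\approx\varepsilon$ suggested by the three bounds of [GKP20] is false. The constant $c$ is small, and we do not improve those three bounds.

The lower bound also applies to approximating all eccentricities, since their maximum can be collected in $O(D)$ rounds.

### The idea

We start from Li's sequential lower bound for directed diameter [Li21], which builds on [BRSVW18]; see also [DW21]. There a vertex is a tuple, and a path erases the name of its source *while* writing the name of its target. If a check fails, the path must erase first and write afterwards, which takes twice as long. Crucially, every intermediate vertex is itself a legal source. Dalirrooyfard, Li and Vassilevska Williams [DLV21] made the construction undirected by letting a vertex hold several partial names.

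We keep this mechanism, but each check is now an independent bit of a set-disjointness instance. Partial names are *labels*, with heights up to $H\approx\varepsilon^{-2}$. Two new features are needed.

* **Few vertices.** In $t$ steps, old labels lose height $t$ and new labels gain at most $t$. So only $O(\log H)$ labels coexist. We arrange that their total description is short.
* **A small cut.** Each check must be performed on the correct player's side. Before crossing the cut, we shorten the source's name and specify the target only up to a set of candidates. A check is singled out by intersecting two sets, and no checkpoint on the way needs to record both.

## 2. States

Fix an even $H\ge4$. Let $k$ be the least power of two greater than $3(\log(H+1)+1)$, and put $\ell=256k$. Let $q$ be a power of two, large in terms of $H$.

Constants in $O(\cdot)$ are absolute. We call data *small* if it has at most $(\log q)^{c(H)}$ possible values, for some $c(H)$ depending only on $H$. From now on $\tilde O$ hides such factors. Write $x_+=\max(x,0)$; the maximum of an empty set is $0$.

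### Sites and switches

View each element of the field $\mathbb F$ of order $q^\ell$ as a string of $\ell$ *digits*, each of $\log q$ bits. Fix disjoint blocks of digit positions, called *slots*. Slot $0$ has 16 positions, and slots $1,\dots,k$ have 128 each.

A *site* is a triple $i=(x_0,x_1,y)\in I=\mathbb F^3$. We use the following sets of sites, where $\tau\in\{0,1\}$.

* A *half* is obtained by fixing one bit. A *subcube* is an intersection of halves. If a site is outside a subcube, some half contains the site and misses the subcube.
* A *cell of type $\tau$* is a subcube obtained by fixing one slot of $x_\tau$.
* A *line of type $\tau$* has the form $\{x_\tau=\xi,\ y=\mu x_{1-\tau}+\zeta\}$. Its *slope* $\mu$ belongs to a fixed $k$-element subset of $\mathbb F$. There are $2kq^{2\ell}$ lines, and lines of different slopes share at most one site.

Take $q$ *symbols* of type $0$ and $q$ other symbols of type $1$. An *entry* is a triple $e=(i,a,b)$, where $i$ is a site and $a,b$ are symbols of different types. Its reverse is $\bar e=(i,b,a)$. The pair $\{e,\bar e\}$ is a *switch*, so there are
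$$K=q^{3\ell+2}$$
switches. The *row* $(i,a)$ consists of all entries $(i,a,\cdot)$.

### Labels

A *label* $L$ has a symbol $b(L)$, a positive integer height $|L|$, a support $\operatorname{supp}L\subseteq I$, and a function $g_L$ from entries to $\{0,\dots,|L|\}$. This function vanishes outside the rows $(i,b(L))$ with $i\in\operatorname{supp}L$. The type of $L$ is the type of its symbol. There are three kinds.

* A *point label* has a single site as its support, and $g_L=|L|$ on its whole row.
* A *line label* has a line, of either type, as its support.
* A *cube label* has an associated cell $C(L)$ of its own type. Its support is a subcube of that cell.

Point and line labels are called *thin*.

A *state* $z$ is a list of labels, each marked *senior* or *junior*. At most one senior point label is designated the *top*. Define
$$f_z(e)=\max_{L\in z}g_L(e),\qquad \varphi_z(e)=f_z(e)-f_z(\bar e).$$
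The vectors $\varphi_z$ will be the vertices of our graph.

Let $\beta$ be the height of the top, or $0$ if there is none. Let $h$ be the largest height of any other label, and let $m$ be the sum of the junior heights. A state is **$S$-admissible** if:

* **(A1)** There are at most two seniors besides the top. Either all seniors are thin, or seniors with different symbols have disjoint supports.
* **(A2)** $\max(\beta,h)+h+m\le S$ and $3m\le S$.
* **(A3)** Cube labels use distinct slots. If cube labels $L,L'$ have the same type and intersecting supports, and $L$ precedes $L'$, then $\operatorname{supp}L'\subseteq C(L)$. If there is a top, no junior uses slot $0$.
* **(A4)** All heights have the same parity.

A *decay* lowers every height by one, replaces each $g_L$ by its minimum with the new height, and removes labels of height zero. It preserves $S$-admissibility. It lowers each value of $f$ by zero or one, so it changes each coordinate of $\varphi$ by at most one.

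**Lemma 2.** Let $z$ be $H$-admissible, let $S=H-2d\ge0$ for an integer $d\ge 0$, and suppose $\beta\le H-d$. After $d$ decays, $z$ is $S$-admissible.

*Proof.* Only (A2) needs checking. If $h\le d$, only the top can survive, with height at most $S$. Otherwise $\max(\beta,h)$ and $h$ both drop by $d$, and $m$ becomes at most $(m-d)_+\le S/3$. ∎

## 3. Routes

The two players are numbered $0$ and $1$. A *route* is built from:

* an even $S$ with $2\le S\le H$;
* an $S$-admissible state $z$ with even heights and fewer than $k$ labels;
* a target row $(i,a)$;
* a map $\omega$ assigning a player, the *owner*, to every switch;
* a starting player $P$.

It will be a sequence $z=z_0,z_1,\dots,z_S$ ending in a single top of height $S$ on the target row. Throughout this section, $\beta,h,m$ and $|L|$ refer to $z$.

Let $\tau$ be the type of $a$. The route is *local* if $z$ has a top with support $\{i\}$. A label $L$ of $z$ is *relevant* if it has type $1-\tau$ and $i\in\operatorname{supp}L$. The *switch of $L$* is then the one containing $(i,a,b(L))$, and $\omega(L)$ denotes its owner.

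### 3.1 The candidate set

Choose a line $\Lambda$ of type $\tau$ through $i$, with a slope used by no line label of $z$. If $z$ has a top at a site other than $i$, let $\Pi$ be a half containing $i$ but not that site. Otherwise put $\Pi=I$.

For each label $L$ that is thin or has $i\notin\operatorname{supp}L$, choose a half that contains $i$ and misses $(\Lambda\cap\operatorname{supp}L)\setminus\{i\}$. This is possible because that set has at most one site or lies in a subcube not containing $i$.

Let $U$ be the intersection of $\Lambda$, $\Pi$ and these halves. Then $i\in U$, and
$$U\cap\operatorname{supp}L\subseteq\{i\}\ \text{ if $L$ is thin},\qquad U\cap\operatorname{supp}L=\emptyset\ \text{ if } i\notin\operatorname{supp}L.\tag{1}$$

### 3.2 The schedule

**Juniors.** List the relevant juniors as $L_1,L_2,\dots$, with the cube labels first, in their order in $z$. Reorder the digit positions of $x_{1-\tau}$ so that the slots of these cube labels come first, in the same order. For $0\le\nu\le\log\ell$, define:

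* $D_\nu$, the sites of $U$ agreeing with $i$ on the first $2^\nu$ digits of $x_{1-\tau}$;
* $U_\nu$, the sites of $U$ agreeing with $i$ on all the other digits of $x_{1-\tau}$.

Since $x_{1-\tau}$ parametrizes $\Lambda$, we have $D_\nu\cap U_\nu=\{i\}$.

Put $\kappa=128$ if $z$ has a top, and $\kappa=16$ otherwise. The *level* $\nu(L_r)$ is the largest integer $\nu\equiv\omega(L_r)\pmod 2$ with $2^\nu\le\kappa r$. Then
$$\kappa r/4<2^{\nu(L_r)}<\ell,\qquad U\cap\operatorname{supp}L_r\subseteq D_{\nu(L_r)}.\tag{2}$$
For a thin label, the inclusion follows from (1). For a cube label, (A3) puts its support inside $C(L_1)\cap\dots\cap C(L_r)$. These cells contain $i$ and fix at least the first $\kappa r$ digits.

Let $\nu_1>\dots>\nu_J$ be the levels that occur (possibly $J=0$), and put $\nu_0=\log\ell$. Define integer *checkpoint times* $t_0<\dots<t_J$ by
$$t_J=S/2,\qquad t_j-t_{j-1}=\tfrac12\sum_{\nu(L)=\nu_j}|L|.$$
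Since $2t_0\ge S-m$, condition (A2) gives
$$t_0\ge S/3,\qquad t_0\ge h,\qquad 2t_0-\beta\ge h.\tag{3}$$
For $i'\in U=U_{\nu_0}$, put $\pi(i')=\max\{t_j:i'\in U_{\nu_j}\}$.

**Seniors.** If all seniors are thin, put $P^*=1-P$. In this case call a relevant senior $L$ *early* if $\omega(L)=P$, and *late* otherwise.

If some senior is not thin, then by (A1) all relevant seniors have the same symbol. Call them all late, and let $P^*$ be the owner of their switch, or either player if there are none.

### 3.3 The states of the route

For $i'\in U$, let the *delay* $\delta_t(i',b)$ be the largest height of a relevant label $L$ with symbol $b$ satisfying one of the following:

* $L$ is late;
* $L$ is early, $i'=i$, and $t<t_0$;
* $L$ is a junior of level $\nu_j$, $i'\in D_{\nu_j}$, and $t<t_j$.

By (1) and (2), every label $L$ of type $1-\tau$ satisfies
$$\delta_t(i',b(L))\ge|L|\quad\text{for } i'\in U\cap\operatorname{supp}L,\ t<t_0.\tag{4}$$
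This also holds at $t=t_0$ unless $L$ is early. Define
$$N_t(i',a,b)=\min\{t-\delta_t(i',b),\ 2\pi(i')-t\}_+\qquad(i'\in U),$$
and set $N_t=0$ on all other entries.

The set $U$ is expensive to describe, so we initially hide $N_t$ under a cheaper function $B_t$. On a local route put $B_t=0$. On a nonlocal route, let $C$ be the cell of type $\tau$ containing $i$ in a slot from $1,\dots,k$ not used by $z$.

For each cube label $L$ of type $\tau$, put $Q_L=C(L)$ if $i\in C(L)$. Otherwise let $Q_L$ be a half, defined by a bit of $x_\tau$, that contains $i$ and misses $C(L)$. Since $x_\tau$ is constant on $\Lambda$, the set $U$ lies in $C$ and in every $Q_L$.

Let $\delta'(i',b)$ be the largest height of a label $L$ of $z$ such that either

* $b(L)=b$ and $i'\in\operatorname{supp}L$, or
* $L$ is a cube label of type $\tau$ and $i'\notin Q_L$.

With $\theta=\lfloor t_0/2\rfloor$, define on a nonlocal route
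$$B_t(i',a,b)=\min\{t-\delta'(i',b),\ 2\theta-t\}_+\qquad(i'\in C\cap\Pi),$$
and set $B_t=0$ elsewhere. By (4),
$$N_t\le B_t\quad\text{on a nonlocal route when } t\le\theta.\tag{5}$$

For $1\le t\le S$, the state $z_t$ consists of the following labels, in this order. Labels of nonpositive height are omitted.

1. **Old labels.** If $t<t_0$, include the labels of $z$ after $t$ decays. If $t\ge t_0$, include none.
2. **The ramp.** It has symbol $a$, height $\min(t,S-t)$ and function $\max(N_t,B_t)$. On a local route it is a line label with support $\Lambda$. Otherwise it is a cube label with cell $C$ and support $C\cap\Pi\cap\bigcap_{|L|>t}Q_L$.
3. **The relay**, if $z$ has a top. It has the top's symbol and height $\beta-t_0-|t-t_0|$.
   * On a nonlocal route it is a cube label. Its cell is the slot-$0$ cell of its type containing the top's site, and its support is that cell minus $\Pi$. Its function equals its height on all its rows.
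   * On a local route it is a line label with support $\Lambda$. Its function equals its height on its rows at sites of $U$, and is zero elsewhere. If the top is early, we also set it to zero on entries with third coordinate $a$.
4. **The new top**, if $t>S/2$. It is the point label of height $t$ on row $(i,a)$.

The ramp's function is bounded by its height and vanishes off its support. By (3), the relay's height is also at most $\min(t,S-t)$, and the relay is absent for $t\le h$.

Statuses are assigned as follows.

* **(i)** If $t<h$ and $3t\le S$, old labels keep their statuses and the ramp is junior.
* **(ii)** If $t<h$ and $3t>S$, the ramp is senior. The old top, if present, stays senior but is no longer designated the top. All other labels are junior.
* **(iii)** If $t\ge h$, all labels are senior. The old or new top, if present, is the top.

**Lemma 3.** Every $z_t$ is $S$-admissible.

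*Proof.* All heights have the parity of $t$, which gives (A4).

For (A3), consider a nonlocal route; a local route adds no cube labels. The ramp uses a free slot. Its support lies inside or is disjoint from the cell of each surviving old cube label of its type. The relay appears only after all old cube labels have disappeared, and its support is disjoint from the ramp's. On any route, the condition on slot $0$ is inherited in case (i) and is vacuous in the other cases.

We check (A1) and (A2) by cases.

(i) Condition (A1) is inherited. The junior heights sum to at most $(m-t)_++t=\max(m,t)\le S/3$. Put $\gamma=\max(\beta,h)$. If $\gamma-t\ge t$, the first expression in (A2) is at most $(\gamma-t)+h+(m+t)\le S$. Otherwise it is at most $2t+\max(m,t)\le\max(2h+m,3t)\le S$.

(ii) Here $m\le S/3<t<h\le S/2$, so the old juniors have disappeared. By (A1), the new junior heights sum to at most $2(h-t)<S/3$. All heights are at most $t$, because $h-t<t$ and $\beta-t\le S-h-t<t$. So (A2) follows from $2t+2(h-t)\le S$. The only seniors are the ramp and possibly the former top. They are thin on a local route and have disjoint supports otherwise.

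(iii) Only a top, the ramp and the relay can be present. The top has height at most $\max(t,S-t)$ and the others at most $\min(t,S-t)$, which gives (A2). On a local route all are thin. On a nonlocal route, the ramp and new top share a symbol and are supported inside $\Pi$. The relay and old top share a symbol and are supported outside $\Pi$. This gives (A1). ∎

Define the *mover* of the step $t\to t+1$ to be $P$ if $t<t_0$, player $\nu_j\bmod 2$ if $t_{j-1}\le t<t_j$, and $P^*$ if $t\ge S/2$. The mover changes only at checkpoint times.

**Lemma 4.** In each step, $\varphi$ changes by at most one on every switch not owned by the mover.

*Proof.* Call the following switches *exceptional* for the step $t\to t+1$:

* those of early labels, if $t+1=t_0$;
* those of juniors of level $\nu_j$, if $t+1=t_j$;
* those of late labels, if $t\ge S/2$.

The mover owns all of these. Fix an entry $e$ of a nonexceptional switch. It suffices to prove the next two claims, which apply equally to $\bar e$.

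*Claim 1: $f(e)$ changes by at most one.* Decaying labels, $B_t$, the relay, and an already present new top change by at most one per step. So does $N_t$ while its delay is unchanged. Three events remain.

* *A delay changes.* At site $i$ this affects only exceptional switches. At a site $i'\ne i$, a junior $L$ of level $\nu_j$ stops counting at time $t_j$, where $i'\in D_{\nu_j}$. Then $i'\notin U_{\nu_j}$, so $\pi(i')\le t_{j-1}$ and $2\pi(i')-t_j\le t_j-|L|$. Thus $N_{t_j}$ is the same as if $L$ still counted.
* *The old labels are dropped at time $t_0$.* By (3), only the top could have survived, with height $\beta-t_0$. The relay has exactly that value on the top's row, except possibly at an exceptional switch.
* *The new top appears with height $S/2+1$.* On its row, $N_{S/2}=S/2$ except at switches of late labels.

*Claim 2: if $f(e)$ increases, then $f(\bar e)$ does not decrease.*

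Suppose first that the relay increases at $e$. Then $h\le 2t_0-\beta\le t<t_0$. The old top has the relay's symbol, so only the ramp can be positive at $\bar e$. On a nonlocal route, the ramp's support misses the relay's. On a local route, the ramp's function is $N_t$, which is nondecreasing up to time $t_0$. Either way, $f(\bar e)$ does not decrease.

Otherwise $e=(i',a,b)$, and one of $N$, $B$ and the new top increases there. We show that $f_{z_t}(\bar e)=0$. Only an old label or the relay could be positive at $\bar e$.

If an old label $L$ is positive there, then $t<t_0$, $|L|\ge t+1$, $b(L)=b$ and $i'\in\operatorname{supp}L$. Hence $B_{t+1}(e)=0$. Also $N_{t+1}(e)=0$, by (4) and the sentence after it, since the switch is not exceptional. The new top is absent. This is a contradiction.

If the relay is positive there, then $t<\beta$. Since $i'\in\Pi$, the route is local, and by the relay's definition the old top is late. Hence $\delta_{t+1}(i',b)\ge\beta$ and $N_{t+1}(e)=B_{t+1}(e)=0$. The new top can increase at $e$ only if $i'=i$ and $t\ge S/2$, which makes the switch exceptional. This is again a contradiction. ∎

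## 4. The vertices and the cut

An *episode*, applied to an $H$-admissible state with fewer than $k$ labels, is one of the following operations.

* Perform one decay.
* Choose an even $S\in[2,H]$ with $\beta\le(H+S)/2$. Decay $(H-S)/2$ times, and once more if the heights are then odd. Follow any route with parameter $S$ for $t$ steps, where $1\le t\le S$.

Lemma 2 shows that the route is defined. Each episode may use any target, owner map and starting player. Its *duration*, the total number of decays and route steps, is at most $H+1$.

A state is *reachable* if some sequence of episodes produces it from the empty state. For such a sequence, let $d_p$ be the duration of episode $p$, let $T_p$ be its ending time, and let $T$ be the final time. Episode $p$ leaves at most three new labels, each of height at most $d_p$. Afterwards these labels lose one unit of height per step until they disappear.

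**Lemma 5.** Every reachable state is $H$-admissible and has fewer than $k$ labels.

*Proof.* Admissibility follows inductively from Lemmas 2 and 3. If a label from episode $p$ survives, then $d_p>\sum_{p'>p}d_{p'}$. So if $s$ episodes have surviving labels, the earliest has duration at least $2^{s-1}$. Hence $3s\le3(\log(H+1)+1)<k$. ∎

Let $V$ be the set of vectors $\varphi_z$ of reachable states. Let $W\subseteq V$ consist of:

* the zero vector;
* the vectors of states consisting of a single top of even height at most $H$;
* the vectors at checkpoint times of routes occurring in episodes.

Both sets depend only on $H$ and $q$.

**Lemma 6.** $|W|=\tilde O(q^{3\ell+1})=\tilde O(K/q)$.

*Proof.* There are $2q^{3\ell+1}$ rows, so it remains to count checkpoints. At time $t_j$, the old labels and the new top are absent, and $B_{t_j}=0$. Thus only $N_{t_j}$ and the relay matter. Put $\nu=\nu_j$.

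The chosen halves, digit order, heights, levels, times and case distinctions are small data. In addition, specify:

* the line $\Lambda$, in $\tilde O(q^{2\ell})$ ways;
* the digits of $x_{1-\tau}$ at $i$, except those in positions $2^{\nu-1}+1,\dots,2^\nu$;
* the symbols of the relevant juniors of level below $\nu$, of which there are fewer than $2^{\nu+1}/\kappa$ by (2);
* the symbol $a$, and the symbols of the at most three late labels;
* if $z$ has a top, its symbol and the 16 digits of the relay's cell.

The specified digits determine $D_{\nu'}$ for $\nu'<\nu$ and $U_{\nu'}$ for $\nu'\ge\nu$. So the data determine $\delta_{t_j}$, and they determine $\pi$ outside $U_\nu$. Inside $U_\nu$ we have $\pi\ge t_j$, so $\pi$ does not affect $N_{t_j}$. The data therefore determine $N_{t_j}$, and they also determine the relay.

By (2), $2^\nu\ge\kappa/2$, so $2^{\nu-1}-2^{\nu+1}/\kappa\ge\kappa/4-1$. The exponent of $q$ in the count is thus at most $3\ell-3+4$ without a top, and at most $3\ell-31+21$ with one. ∎

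**Lemma 7.** $|V|\le q^{O(\log H)}$.

*Proof.* Fix a sequence of episodes. We give a short description of its final vector.

*Remembered episodes.* Put $\sigma_p=T-T_p$, $M_p=\max_{p'>p}d_{p'}$ and $\rho_p=\sigma_p-M_p$. Call episode $p$ *remembered* if
$$T-T_p<2d_p+M_p,$$
that is, if $\rho_p+1\le2d_p$. Such an episode starts after time $T-4(H+1)$.

Neither $\sigma$ nor $\rho$ decreases when we pass from $p$ to $p-1$. Suppose $p$ is remembered. If $d_p\le M_p$, then $\rho_{p-1}+1=\rho_p+1+d_p\ge\frac32(\rho_p+1)$. Otherwise $\sigma_p+1\le3d_p$, and so $\sigma_{p-1}+1\ge\frac43(\sigma_p+1)$.

Thus each remembered episode multiplies $(\rho+1)(\sigma+1)$ by at least $4/3$, and leaves it at most $(4H+5)^2$. There are therefore $O(\log H)$ remembered episodes.

*Long episodes.* Call an episode *long* if it follows a route for $t>\theta$ steps. By (3), its duration is at least $(H-S)/2+S/6\ge H/6$. Only long episodes create point labels.

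*The record.* For each remembered episode, record its target symbol and the symbols and cells of the labels it creates. Also record the target sites of the $O(1)$ long episodes ending after time $T-5(H+1)$. Apart from small data, the record has $q^{O(\log H)+O(\ell)}=q^{O(\log H)}$ possible values.

Say that an object is *known* if the record and small data determine it. The target site of a remembered long episode is known. So is the target site of a remembered local episode: it is the site of a top, created by a long episode that ended at most $H$ steps before this one began.

It follows that the supports of point labels, line labels and relays created in remembered episodes are known. So are the functions of those point labels and relays.

*The surviving labels.* A label surviving from episode $p$ has $T-T_p<d_p$, so $p$ is remembered. It remains to handle a ramp. If its route stopped at step $t$ and $\Delta=T-T_p$, its current function is
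$$\min\{\max(N_t,B_t),\ \min(t,S-t)-\Delta\}.$$
Delays of at most $\Delta$ have no effect on this expression. So only labels $L$ of height greater than $\Delta$ at the start of that route matter.

Suppose such an $L$ was created in episode $p'<p$. Then $\Delta<d_{p'}-(T_{p-1}-T_{p'})$, which gives
$$T-T_{p'}<d_{p'}+d_p.$$
So $p'$ is remembered, and the symbol and any cell of $L$ are known.

If $L$ is itself a cube ramp, its support also involves the cells of older labels still present at time $T_{p'}$. Such a label comes from an episode $p''<p'$ with $d_{p''}>T_{p'}-T_{p''}\ge d_{p'}$. Hence
$$T-T_{p''}<d_{p''}+d_{p'}+d_p<2d_{p''}+d_p,$$
so $p''$ is remembered too. Thus the support of $L$ is known in every case.

The contribution of $B_t$ is therefore known. If episode $p$ is long or local, its target site is known, and so is the contribution of $N_t$. Otherwise $N_t\le B_t$ by (5). Every surviving label's function is known, and hence so is the final vector. ∎

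## 5. The lower bound

Player $P\in\{0,1\}$ receives a set $X_P$ of switches. Define a graph $G(X_0,X_1)$ on $V\times\{0,1\}$ as follows.

* Distinct vertices $(\varphi,P)$ and $(\varphi',P)$ are adjacent if $|\varphi(e)-\varphi'(e)|\le1$ for every entry $e$ of every switch in $X_P$.
* The vertices $(\varphi,0)$ and $(\varphi,1)$ are adjacent if $\varphi\in W$.

Side $P$ depends only on $X_P$, and the cut consists of $|W|$ fixed edges. On either side, a decay follows an edge or stays at the same vertex. Every vertex is therefore within distance $H$ of the zero vector on its side, and the diameter is at most $2H+1$.

**Lemma 8.** If $X_0\cap X_1\ne\emptyset$, the diameter is at least $2H$. If $X_0\cap X_1=\emptyset$, it is at most $H+\log\ell+3$.

*Proof.* Suppose the switch of $e=(i,a,b)$ lies in both sets. Every edge changes $\varphi(e)$ by at most one. The single tops of height $H$ on rows $(i,a)$ and $(i,b)$ have $\varphi(e)=H$ and $\varphi(e)=-H$. Their distance is at least $2H$.

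Now suppose the sets are disjoint. Assign each switch an owner whose set does not contain it. By Lemma 4, each route step is an edge, or stays at the same vertex, on the mover's side.

Take two vertices, represented by reachable states $z$ and $z'$. Let $s$ be the largest height in either state, and assume it occurs in $z'$. If $s\le H/2$, decaying both states to zero gives a path of length at most $H+1$.

Otherwise put $d=H-s$ and $S=H-2d$. By (A2), $z'$ has a top of height $s$, and its other labels have height at most $d$. So $d$ decays turn $z'$ into a single top of height $S$.

Starting from $z$, perform a full episode with parameter $S$ toward that top's row. Use the owners chosen above, and let the starting player be the side of the first vertex. The episode is allowed because all heights in $z$ are at most $s=(H+S)/2$.

Change sides when necessary at the $J+1$ checkpoints and at the final top. All these vectors lie in $W$. Finally, reverse the $d$ decays of $z'$. The total length is at most
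$$(d+1)+S+(J+2)+d\le H+\log\ell+3.\qquad∎$$

We use two known bounds for set disjointness on a universe of size $K$, with error at most $1/3$. Randomized protocols need $\Omega(K)$ bits [KS92, Raz92]. Quantum protocols with $r$ messages need $\tilde\Omega(K/r+r)$ qubits [BGKMT15]. The simulation below is the standard one, as in [FHW12] and, for the quantum model, [LM18].

**Proof of Theorem 1.** Since $\ell=O(\log H)$, we can choose an even $H=O(\varepsilon^{-2})$ with $\varepsilon H/2\ge\log\ell+5$. Put $s=\lceil A\rceil+2$, and replace every edge of $G(X_0,X_1)$ by a path of $s$ edges. Assign the interior vertices of cut paths to side $0$. The cut still has $|W|$ edges, and each side has at most $s|V|^2$ vertices.

By Lemma 7, for every sufficiently large $n$ we can choose a power of two $q=n^{\Theta(1/\log H)}$ with $2s|V|^2\le n$. Attach leaves to the two zero vertices until the sides have $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ vertices. The resulting graph has at most $2n$ edges. Every vertex is within distance $s/2$ of an original vertex, so the diameter is at most $s(2H+2)$.

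If the inputs are disjoint, Lemma 8 shows that a correct estimate satisfies $\hat D\le s(H+\log\ell+4)$. If they intersect, then
$$\hat D\ge\frac{2sH}{2-\varepsilon}-A\ge s(H+\log\ell+5)-A>s(H+\log\ell+4).$$
Thus the estimate decides disjointness.

The players can simulate an $R$-round algorithm by exchanging the messages that cross the cut. This takes $O(R)$ messages and $O(R|W|\log n)$ bits or qubits in total. By Lemma 6, we get $R=\tilde\Omega(q)$ classically and $R=\tilde\Omega(\sqrt q)$ quantumly. In both cases, for large $n$,
$$R\ge q^{1/3}=n^{\Omega(1/\log H)}=n^{\Omega(1/\log(1/\varepsilon))}.\qquad∎$$
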